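\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{definition}{Definition}[section]
\newtheorem{examples}{Examples}[section]

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\cl}{cl}

\title[Gaussian forms on self-similar continua]{Intrinsic metrics and Gaussian Dirichlet forms on self-similar continua}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which homogeneously self-similar compact spaces carry a Dirichlet form with two-sided Gaussian heat kernel bounds whose intrinsic metric is quasisymmetric to the given metric. The criterion is topological: the space must be connected and locally connected, and single points must not cut off arbitrarily small pieces. The existence part holds for all approximately self-similar spaces and allows local cut points. In particular, the boundary of a hyperbolic group is quasisymmetric to a space with a doubling measure and a Poincar\'e inequality if and only if the group is one-ended.
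\tableofcontents
\end{abstract}
\maketitle

\section{Introduction}

A strongly local Dirichlet form and an energy dominant measure determine an intrinsic metric. Hinz, Kelleher and Teplyaev \cite{HKT} showed that for local resistance forms on compact spaces and suitable measures this metric is geodesic, and they identified it with the Connes distance of a Dirac operator. This provides many fractals with the basic objects of Riemannian geometry. It does not tell whether the metric controls the analysis as it does on a closed manifold. The usual test for such control is a two-sided Gaussian heat kernel estimate, or equivalently volume doubling together with a Poincar\'e inequality, \cite{St96}. In this article we ask which self-similar spaces admit a structure of this kind.

Kigami \cite{Ki} proved Gaussian estimates for the Sierpinski gasket with the Kusuoka measure, see also \cite{Ka}. Kajino and Murugan \cite{KM} studied whether a given diffusion can be made Gaussian by a time change and a quasisymmetric change of metric, and showed that this fails for the standard diffusions on the Vicsek set and on higher dimensional gaskets. A parallel question asks whether a self-similar space, such as the boundary of a hyperbolic group, is quasisymmetric to a Loewner space, \cite{BK, Kl}. For the Sierpinski carpet negative answers have recently appeared, \cite{N1, N2}. In the first question the Dirichlet form is prescribed, and in the second the measure has to be Ahlfors regular. We drop both restrictions and prescribe only the quasisymmetry class.

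Many fractal spaces with Poincar\'e inequalities are known, for instance those of Bourdon and Pajot \cite{BP}, Laakso \cite{La}, Cheeger and Kleiner \cite{CK}, Kleiner and Schioppa \cite{KS}, Cheeger and Eriksson-Bique \cite{CE}, and Anttila, Eriksson-Bique and Rainio \cite{AER}. These results rely on special combinatorial descriptions of the spaces. Our main result, Theorem \ref{T:main}, applies to every approximately self-similar Peano continuum in which points do not cut off arbitrarily small pieces. For homogeneously self-similar spaces this condition is also necessary, Theorem \ref{T:iff}. The forms we obtain are not claimed to be self-similar or to be time changes of known diffusions, so we do not address the problem of \cite{KM} itself.

We construct a height function and a flow along which it increases, on a sequence of graphs embedded in the space. Increments of the height give the metric, and flux times increment gives the measure. This point of view is suggested by \cite{AER, CK} and by the role of harmonic functions in \cite{KM}. As in the construction of doubling measures in \cite{VK}, the main task is to keep neighboring values comparable at all scales. Local cut points are a particular obstacle, because the net flux through such a point cannot be corrected at any later stage. We therefore use graphs that record local cut points exactly, and we control the flux only along short cycles. Its comparability across cut points is deduced afterwards. We also use the classical ear construction of vertex orderings, cf. \cite{LEC}, and the passage from weights to metrics by chains, cf. \cite{Ca}.

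Section \ref{S:results} contains the results. Section \ref{S:networks} introduces the graphs, and Section \ref{S:flows} refines potentials and flows on them. The metric and the measure are constructed in Section \ref{S:metric}, and the Poincar\'e inequality is proved in Section \ref{S:PI}. The existence of the graphs is shown in an appendix.

We write $|x-y|$ for the given metric, $B(x,r)$ for its open balls and $U^r$ for the $r$-neighborhood of a set $U$.

\section{Gaussian forms on self-similar spaces}\label{S:results}

Let $X$ be a compact metric space with more than one point. A metric $d$ on $X$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $d(x,y)/d(x,z)\leq\eta(|x-y|/|x-z|)$ whenever $x\neq z$.

Following \cite{BK, Kl} we call $X$ \emph{approximately self-similar} if there is $L_0$ such that every ball $B(x,r)$, $r\leq\diam X$, with its metric divided by $r$, is $L_0$-bi-Lipschitz equivalent to an open subset of $X$. We call $X$ \emph{homogeneously self-similar} if in addition there are $r_*,c>0$ such that every ball of radius $r_*$ has an open embedding into every $B(x,r)$ that multiplies distances by factors between $cr$ and $r/c$. A \emph{twig} is a component of $X\setminus\{y\}$ for some $y\in X$. We say that $X$ has \emph{no small twigs} if their diameters are bounded away from zero. This holds for every continuum without cut points.

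We call $(X,d,\mu)$ a \emph{$p$-PI space} if $\mu$ is doubling and there is $C$ such that
\[\frac1{\mu(B)}\int_B|f-f_B|\,d\mu\leq Cs\Big(\frac1{\mu(CB)}\int_{CB}(\Lip f)^p\,d\mu\Big)^{1/p}\]
for all $d$-balls $B$ of radius $s$ and all Lipschitz functions $f$. Here $\Lip f$ is the pointwise Lipschitz constant. In a compact PI space the length metric is bi-Lipschitz equivalent to $d$, \cite[Chapter 8]{HKST}.

A strongly local regular Dirichlet form on $L_2(X,\mu)$ will be called \emph{Gaussian} if $\mu$ is energy dominant, the intrinsic metric $d=d_{\Gamma,\mu}$ is geodesic and induces the topology, and the heat kernel satisfies
\[\frac{c\,e^{-Cd(x,y)^2/t}}{\mu(B_d(x,\sqrt t))}\leq p_t(x,y)\leq\frac{C\,e^{-cd(x,y)^2/t}}{\mu(B_d(x,\sqrt t))},\qquad t>0.\]
Every compact $2$-PI space carries a Gaussian form, namely Cheeger's, whose intrinsic metric is bi-Lipschitz equivalent to $d$, \cite{Ch, St95, St96}. Conversely, a Gaussian form makes $(X,d_{\Gamma,\mu},\mu)$ a $2$-PI space, \cite{KZ, St96}.

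\begin{theorem}\label{T:main}
Let $X$ be approximately self-similar, connected and locally connected, and assume it has no small twigs. Then for every $p>1$ there are a geodesic quasisymmetric metric $d$ and a measure $\mu$ such that $(X,d,\mu)$ is a $p$-PI space. In particular, $X$ carries a Gaussian Dirichlet form with quasisymmetric intrinsic metric.
\end{theorem}

The proof occupies the remaining sections.

\begin{theorem}\label{T:iff}
For homogeneously self-similar $X$ the following are equivalent.
\begin{enumerate}
\item[(i)] $X$ carries a Gaussian Dirichlet form with quasisymmetric intrinsic metric.
\item[(ii)] $X$ is quasisymmetric to a $p$-PI space for some $p<\infty$.
\item[(iii)] For every $p>1$, $X$ is quasisymmetric to a $p$-PI space.
\item[(iv)] $X$ is connected and locally connected and has no small twigs.
\end{enumerate}
\end{theorem}

\begin{proof}
Given Theorem \ref{T:main}, it remains to show that (ii) implies (iv). We may assume that the PI space $(X,d,\mu)$ is geodesic, so $X$ is connected and locally connected. Suppose there is a twig of diameter less than $r_*/2$. Then every ball contains a twig that contains a ball of comparable radius, and hence carries a definite fraction of the measure. By repeated use of Vitali's covering lemma, for any $\varepsilon>0$ finitely many twigs with disjoint closures and $d$-diameters below $\varepsilon$ cover $X$ up to measure $\varepsilon$. The map $\pi$ that collapses each of them to its boundary point is $1$-Lipschitz, and $\Lip(f\circ\pi)=0$ on these twigs. Applying the Poincar\'e inequality to $f\circ\pi$ and letting $\varepsilon\to0$, we find that every Lipschitz function $f$ is constant. This is absurd.
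\end{proof}

\begin{corollary}
The boundary of an infinite hyperbolic group, with a visual metric, satisfies any one of \textup{(i)--(iii)} if and only if the group is one-ended.
\end{corollary}

\begin{proof}
The boundary is approximately self-similar, \cite[Proposition 3.3]{BK}. It is connected exactly if the group is one-ended. In this case it is locally connected and has no cut points, \cite{BM, Bo, Sw}.
\end{proof}

\begin{examples}\mbox{}
\begin{enumerate}
\item[(i)] The corollary includes one-ended groups that split over $\mathbb Z$. Their boundaries have dense local cut points.
\item[(ii)] Julia sets of hyperbolic rational maps are homogeneously self-similar by Koebe's distortion theorem, and they are locally connected if connected. Hence a connected one satisfies (i) exactly if it has no small twigs.
\item[(iii)] Theorem \ref{T:main} applies to the Sierpinski carpet, the Menger sponge and the gaskets in all dimensions $N\geq2$.
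\end{enumerate}
In each positive case the generator has discrete spectrum. By \cite[Section 5]{HKT} the intrinsic metric is then the Connes distance of a (possibly kernel degenerate) spectral triple.
\end{examples}

\section{Networks}\label{S:networks}

From now on $X$ is as in Theorem \ref{T:main}. It is doubling, and any $x,y$ are joined by an arc of diameter at most $C|x-y|$, see the appendix. Unless stated otherwise, $C$ denotes constants that depend only on $X$ and $p$.

A \emph{graph} in $X$ consists of finitely many vertices and arcs between them, the edges, which meet only in endpoints. For edges $e,e'$ at a vertex $v$ let $\sigma(e,e')$ be the infimum of all $R$ such that the germs of $e$ and $e'$ at $v$ lie in one component of $B(v,R)\setminus\{v\}$. The classes of the equivalence relation $\sigma=0$ are the \emph{sides} of $v$.

\begin{definition}
A graph $G$ is a \emph{network at scale $r$}, with constants $C_0$ and $\delta$, if the following hold.
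\begin{enumerate}
\item[(N1)] Edges have diameter at most $C_0r$, and every point of $X$ is within $C_0r$ of a vertex.
\item[(N2)] If an arc $\alpha\subset X$ joins two points of $G$, then so does a path in $G\cap\alpha^{C_0r}$. If $\alpha$ avoids a given vertex, the path can be chosen to avoid it too.
\item[(N3)] Each edge is divided into at least seven consecutive arcs, its \emph{pieces}. Disjoint pieces have distance at least $\delta r$. If $\sigma(e,e')>0$ at $v$, then the pieces at $v$ have diameter at most $\sigma(e,e')/2$.
\item[(N4)] At a vertex of degree at least four every side has at most two edges.
\end{enumerate}
\end{definition}

\begin{theorem}\label{T:networks}
There are $C_0$ and $\delta$ such that networks exist at all small scales.
\end{theorem}

This is proved in the appendix. By (N3) and doubling, a ball of radius $Rr$ meets a number of edges bounded in terms of $R$. Let $D$ bound the degrees. Two edges are called \emph{$R$-cyclic} if they are equal or lie on a common cycle of diameter at most $R$. Recall that in any graph, being equal or lying on a common cycle is an equivalence relation on edges.

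\begin{lemma}\label{L:lift}
There is $\delta_1>0$ with the following property. If $G,G'$ are networks at scales $r,r'$ and $r'/r$ is small, then $G'$ contains a subdivision $S=\bigcup_eS_e$ of $G$. We identify the vertices of $G$ with their counterparts in $S$. Each path $S_e$ contains a subpath $Q_e$ with $2n+1$ edges, $n=\lfloor\delta_1r/r'\rfloor$, and middle edge $e^*$. Let the \emph{star} $T_v$ be the component of $v$ after all $e^*$ are removed from $S$. Then:
\begin{enumerate}
\item[(L1)] $S_e\subset e^{Cr}$, and distinct vertices of $G$ have distance at least $\delta r/2$ as points of $S$.
\item[(L2)] $Q_e$ is a shortest path in $G'$ between the two remaining parts of $S_e$, and it has distance at least $\delta r/2$ from all other $S_{e'}$. Vertices of different stars that are at most $n$ steps apart lie on a common $Q_e$.
\item[(L3)] If an edge of $S_e$ and an edge of $S_{e'}$ are $R$-cyclic, then $e,e'$ are $C(R+r)$-cyclic.
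\item[(L4)] For every edge $ax$ of $G'$ there is a path of diameter at most $Cr$ from $x$ to a vertex of $G$ that avoids $a$.
\item[(L5)] Every edge $g$ of $G'$ is $Cr$-cyclic with an edge of some $S_e$. If $g$ is within $\delta_1r$ of $e^*$, this holds for that $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since there are no small twigs, for every edge $ax$ an arc avoiding $a$ leads from $x$ to a definite distance. With (N2) this shows that all degrees are at least two, and it gives (L4) once the vertices of $G$ have been placed.

Below, ``near'' means within $Cr'$. For each edge $e$ of $G$, follow all its pieces but the first and last in their order by (N2), and erase loops. This gives disjoint paths $M_e$ in $G'$. We connect them at each vertex $v$.

If $v$ has one side, its degree is two or three. From a vertex of $G'$ near $v$ follow each piece at $v$ until $M_e$ is first met. A minimal subtree joining the endpoints is a path or a tripod. An inner vertex of the path, respectively the center of the tripod, represents $v$.

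Suppose $v$ has several sides, and let $\sigma_v$ be the least positive value of $\sigma$ at $v$. Paths near the pieces at $v$ stay in $B(v,\sigma_v)$, where $v$ separates the sides. Hence $v\in G'$ by (N2). For a side $\{e\}$ take a path from $v$ to $M_e$ near the first piece. For a side $\{e,e'\}$, every vertex other than $v$ misses one of the two first pieces. So by (N2) and Menger's theorem, applied with $M_e$ and $M_{e'}$ contracted, there are paths near these pieces from $v$ to $M_e$ and to $M_{e'}$ that meet only at $v$. Paths for different sides meet only at $v$. If $v$ is not a vertex of $G'$, it has degree two, and we represent it by an endpoint of the edge that contains it.

Now cut the resulting path $S_e$ where it leaves the fourth piece. Take its last vertex that is $2n+1$ steps away from the first part, and join this vertex to the first part by a shortest path $Q_e$. Discard what is bypassed. For small $\delta_1$, (N3) gives (L1) and (L2).

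For (L3) take a path in $G$ of diameter at most $C(R+r)$ that starts with $e$ and ends with $e'$. The part of its lift between the two given edges forms a $2$-connected graph with the given cycle. Thus at each inner vertex the two lifted edges lie on a cycle of diameter at most $C(R+r)$. By construction the corresponding edges of $G$ then have $\sigma\leq C(R+r)$, and by (N2) they lie on a common cycle. All these cycles lie in one ball of radius $C(R+r)$, which gives (L3).

For (L5) take a path of diameter at most $Cr$ that starts with $g$, and stop it at its first point $y\in S$. If $g$ is within $\delta_1r$ of $e^*$ we can arrange $y\in S_e$, by (L2). By (L4) consecutive edges of this path lie on a common cycle in $B(y,Cr)$, and so do the last edge and an edge of $S$ at $y$.
\end{proof}

\section{Potentials and flows}\label{S:flows}

A \emph{pair} $(u,F)$ on a network consists of a function $u$ on the vertices and a flow $F$. We require that $u$ has a nonzero increment $\rho(e)>0$ along each edge, and that $F$ sends a positive flux $F(e)$ in the direction of increase. Kirchhoff's law holds except at certain vertices, the \emph{terminals}. We regard $F$ as a $1$-chain. The \emph{mass} of $e$ is $F(e)\rho(e)$. For $t\in\mathbb R$ let $\nu_t$ be the measure that puts weight $F(e)$ at the lower end of each edge crossing the level $t$.

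Let $\kappa$ be a large number, always chosen after the other parameters. Consider the following conditions.
\begin{enumerate}
\item[$\mathbf P(R,L)$:] In each ball of radius $R$ the differences $|u(a)-u(b)|$, $a\neq b$, are positive and agree up to a factor $\kappa^L$.
\item[$\mathbf F(R,L)$:] The fluxes of $R$-cyclic edges agree up to a factor $\kappa^L$.
\end{enumerate}
Let $G,G'$ be as in Lemma \ref{L:lift}. In this section ``bounded'' and $\lesssim$ refer to bounds that may depend on $r/r'$ but not on $\kappa$.

\begin{definition}
A pair $(u',F')$ on $G'$ is a \emph{refinement} of $(u,F)$ with \emph{range} $R$ and \emph{exponent} $L'$ if:
\begin{enumerate}
\item[(R1)] $u'=u$ on the vertices of $G$, and $u'(x)$ lies between the minimum and the maximum of $u$ on $B(x,R)$.
\item[(R2)] $F'=\sum_eF(e)\gamma_e+\sum_zw_zz$, where $\gamma_e$ is a path between the ends of $e$ and the $z$ are cycles, all of diameter at most $R$. Moreover
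\[\sum_{g\in\gamma_e}\rho'(g)\leq2\rho(e),\qquad \sum_{\gamma_e\ni g}F(e)+\sum_{z\ni g}|w_z|\leq20F'(g).\]
\item[(R3)] For almost every $t$, $\nu'_t$ arises from $\nu_t$ by moving weight over distances at most $R$.
\item[(R4)] Each edge $g$ is $R$-cyclic with an edge of some $S_e$ such that $\kappa^{-L'}\leq F'(g)/F(e)\leq\kappa^{L'}$.
\end{enumerate}
\end{definition}

By (L3) and (R4), for $R_1\geq C(R+r)$ we have
\begin{equation}\label{E:inherit}
\mathbf F(R_1,L)\text{ for }F\quad\Longrightarrow\quad\mathbf F(R_1/C,L+2L')\text{ for }F'.
\end{equation}
In this case $F'(g)$ and $F(e)$ also agree up to $\kappa^{L+L'}$ for all $g\in S_e$.

We use two elementary devices. The first produces flows. Let $u'$ be given, and let $F_0$ be a nonnegative flow with support $H$. If an edge $g\notin H$ lies on a monotone path with ends in $H$, close this path in $H$ to a cycle $z_g$, oriented so that $g$ ascends. Add positive multiples of such cycles to $F_0$, and suppose that those descending along any edge have total weight at most half of $F_0$ there. Then $F_0$ plus all cycle weights is at most three times the new flux. Since a cycle crosses each level equally often in both directions, $\nu_t$ changes only by moves inside single cycles.

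In particular, suppose $u'$ extends $u$, all $S_e$ are monotone, and every other edge lies on a monotone path of diameter at most $R$ with ends in $S$. Then
\begin{equation}\label{E:fill}
F'=\sum_eF(e)S_e+\sum_{g\notin S}w_gz_g,\qquad w_g=\kappa^{-22}\min\{F(e):z_g\text{ has an edge in }S_e\},
\end{equation}
gives a refinement with range $C(R+r)$ and exponent $23$.

The second device produces potentials. A \emph{ranking} of a subgraph $H\subset G'$ that contains the vertices of $G$ assigns to each vertex $x$ a nearby vertex $b(x)$ of $G$, with $b(v)=v$, and orders each \emph{plateau} $b^{-1}(v)$ linearly. Nearby vertices are compared first by $u\circ b$ and then by this order. An \emph{ear} is a path with distinct ends that meets $H$ only in these ends. When we add an ear, its inner vertices join the plateau of the lower end and are inserted, in their order, directly above that end. So ears are monotone.

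Any ranking can be \emph{completed} to $G'$. By (L4), all edges within $Cr$ of a vertex of $G$ can be covered by ears that stay within a larger distance $Cr$. We do this for far apart vertices simultaneously, in $C$ rounds. Then $|x-b(x)|\leq Cr$, and every added edge lies on a monotone path of diameter at most $Cr$ with ends in $H$. These constants do not depend on $r/r'$. If $\mathbf P(Cr,L)$ holds and $M>L$, the ranking is realized by a function $u'$ that extends $u$, is equally spaced on each plateau, and satisfies
\begin{equation}\label{E:plateau}
|u'(x)-u(b(x))|\leq\kappa^{-M}\min_{e\ni b(x)}\rho(e).
\end{equation}
The spacing is $\gtrsim$ the right hand side.

The first refinement concentrates the mass at the edges $e^*$.

\begin{lemma}\label{L:coarse}
Let $A$ be large, depending on $X$, and assume $\mathbf P(Ar,10)$ and $\mathbf F(Ar,10)$. For every small ratio $r'/r$ there is a refinement with range $Cr$ and exponent $23$ that satisfies $\mathbf P(r,33)$ and \eqref{E:plateau} with $M=22$. On $S_e$ we have $F(e)/2\leq F'\leq2F(e)$. Every edge $g\neq e^*$ in $S_e$ or within $\delta_1r$ of $e^*$ has mass at most $\kappa^{-1}F(e)\rho(e)$.
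\end{lemma}

\begin{proof}
Rank $S$ with the stars as plateaus so that all $S_e$ are monotone. Complete the ranking and use \eqref{E:fill}. Only the last claim, for $g\notin S$, needs comment. By (L3) and (L5) we have $F'(g)\lesssim\kappa^{10-22}F(e)$, and $\rho'(g)\leq2\kappa^{10}\rho(e)$.
\end{proof}

The second refinement restores the regularity of the potential.

\begin{lemma}\label{L:potential}
Given $L$ and $W$ there are $\varepsilon\leq1/W$, $R$ and $c>0$ with the following property. If $r'=\varepsilon r$ and $\mathbf P(Rr,L)$ holds, then there is a refinement with range $Rr$ and exponent $23$ that satisfies $\mathbf P(Wr',4)$. Moreover, for distinct vertices with $|x-y|\leq2Wr'$,
\begin{equation}\label{E:sep}
|u'(x)-u'(y)|\geq c\min\{|u'(x)-u(v)|:v\in B(x,Rr)\text{ a vertex of }G\}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Levels.} Assign each vertex to a star $T_v$ that is nearest in the number of steps, in such a way that a shortest path to $T_v$ runs inside the resulting set $P_v$. Put $u_0=u(v)$ on $P_v$. A \emph{$j$-wall} is an edge along which $u_0$ changes by at least $\kappa^j$. Choose $W_1$ so that vertices within $2Wr'$ are at most $W_1$ steps apart. For decreasing $j\in\mathbb Z$, starting with the empty set, define $U_j$ as follows.
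\begin{enumerate}
\item[(a)] Take the ends of all $j$-walls and all vertices within $W_1$ steps of $U_{j+1}$.
\item[(b)] With any vertex of $T_v$ add all vertices of $T_v$ behind it, as seen from $v$.
\item[(c)] Add all vertices of $P_v$ that are now cut off from $v$ in $P_v$.
\end{enumerate}
The \emph{level} of $x$ is $\ell(x)=\max\{j:x\in U_j\}$. It changes by at most one in $W_1$ steps, and it is nondecreasing along $T_v$ away from $v$. Each $x\in P_v$ has a \emph{return path} to $v$ in $P_v$ along which $\ell$ is nonincreasing.

Put $n_0=(L+2)W_1$ and fix $\varepsilon$ so that $n\geq10n_0$. We claim that for large $R$
\begin{equation}\label{E:protect}
\kappa^{\ell}\leq\rho(e)\text{ on }S_e,\qquad\kappa^{\ell(v)}\leq\text{every difference of $u$ in }B(v,Rr).
\end{equation}
Let $e=vw$, and let the largest difference in $B(v,Rr)$ lie in $[\kappa^J,\kappa^{J+1})$. The sets $U_j$ spread by a bounded multiple of $r$ per stage, whereas differences grow by at most $\kappa^L$ over the distance $Rr$. So $U_{J+1}$ misses $B(v,Rr/2)$ if $R$ is large.

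Let $\Sigma$ be $S_e\cup T_v\cup T_w$ without the interiors of the $Q_{e'}$, $e'\neq e$. For $i\leq n_0$ let $N_i$ consist of the vertices within $i$ steps of $\Sigma$. Property (L2) has three consequences. First, only $P_v$ and $P_w$ meet or touch $N_i$. Second, on each branch of $T_v$ or $T_w$ the vertices outside $N_i$ form a final segment. Third, each $x\in N_i\cap P_v$ is joined to $v$ in $N_i\cap P_v$, and likewise for $w$. Indeed, either a shortest path from $x$ to $\Sigma$ stays in $P_v$, or $x$ is close to $Q_e$ and its shortest path to $S$ inside $P_v$ ends on $S_e$.

Hence, if $\kappa^j>\rho(e)$ and $U_{j+1}$ misses $N_i$, then $U_j$ misses $N_{i-W_1}$. At most $L+1$ stages are relevant, and the first part of \eqref{E:protect} follows. For the second use $T_v$ without the interiors of all $Q_{e'}$ in place of $\Sigma$. There are no walls near this set. Note also that the number of levels occurring in $B(v,Rr/2)$ is bounded independently of $R$.

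\emph{Step 2: Values.} Call $x,y$ close if $|x-y|\leq R_0r$, where $R_0r$ is large compared with the diameters of the $P_v$ and of the paths in (L4). We define $u'$ successively, so that each new vertex $x$ satisfies
\begin{equation}\label{E:inv}
|u'(x)-u_0(x)|\lesssim\kappa^{\ell(x)},\qquad|u'(x)-u'(y)|\gtrsim\kappa^{\ell(x)}.
\end{equation}
Here $y\neq x$ is any treated vertex within $2R_0r$ that belongs to $G$ or has level $\ell(x)$. For large $\kappa$ this and \eqref{E:protect} imply, for all distinct close treated vertices,
\begin{equation}\label{E:gap}
|u'(x)-u'(y)|\gtrsim\kappa^{\max(\ell(x),\ell(y))}.
\end{equation}
To \emph{fill} a path from a treated end, along which $\ell$ is nondecreasing, we move $u'$ in a prescribed direction. The step to $x$ is at most $\theta\kappa^{\ell(x)}$, with $\theta$ small, and it stays away from the boundedly many values forbidden by \eqref{E:inv}. We first fill the stars from their centers, in the directions of the edges of $G$. By \eqref{E:protect} all $S_e$ become monotone. Now suppose all vertices of level above $j$ are treated.

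If a $j$-wall has an untreated end, prolong it at its untreated ends along return paths up to the first treated vertices. These lie in different sets $P_v$, so we obtain an ear. The values at its ends differ by $\gtrsim\kappa^j$. This follows from \eqref{E:gap} if one end has level at least $j$, and from \eqref{E:inv} otherwise. Fill both prolongations towards each other.

Every remaining vertex of level $j$ is joined in $U_j$, within bounded distance, to a treated vertex. So consider an untreated $x$ of level $j$ with a treated neighbor $a$ of level at least $j$. If $\ell(a)>j$, continue $ax$ along a return path. If $\ell(a)=j$, continue along the path from (L4), and switch to a return path as soon as the level drops below $j$. Stop at the first treated vertex. We obtain an ear with one end of level at least $j$, and with nondecreasing levels starting from the other end. Fill it from that other end. By \eqref{E:gap} it becomes monotone if $\theta$ is small enough. No $j$-wall is crossed, so \eqref{E:inv} persists.

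Treating far apart ears simultaneously, we finish level $j$ in a bounded number of rounds. Vertices of lower level are met only on return paths and are filled with a fixed $\theta$. So the constants in \eqref{E:inv} deteriorate only during the rounds of their own level, and they are bounded. Since boundedly many levels occur, each edge lies on a monotone path of bounded length with ends in $S$. Define $F'$ by \eqref{E:fill} and take $R$ large. For distinct $x,y$ within $2Wr'$ we have $\kappa^{\ell(x)}\lesssim|u'(x)-u'(y)|\lesssim\kappa^{\ell(x)+2}$. This gives $\mathbf P(Wr',4)$ and, with \eqref{E:inv}, also \eqref{E:sep}.
\end{proof}

The third refinement restores the regularity of the flux along short cycles.

\begin{lemma}\label{L:flux}
Let $W$ be large, depending on $X$. Given $A$ and $L$ there are $\varepsilon\leq1/A$ and $R$ with the following property. If $r'=\varepsilon r$ and $\mathbf P(Wr,4)$ and $\mathbf F(Rr,L)$ hold, then there is a refinement with range $Cr$ and exponent $L+10$ that satisfies $\mathbf P(Ar',10)$, $\mathbf F(Ar',9)$ and \eqref{E:plateau} with $M=5$.
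\end{lemma}

\begin{proof}
\emph{Step 1: A floor.} Put $\cl(e)=\lfloor\log_\kappa F(e)\rfloor$. Let $R_1=Cr$ exceed the constant in (L5) and the diameters of all cycles used below. For an edge $g$ of $G'$ let $\beta(g)$ be the minimum of $\cl(e)+i$ over all chains $g=g_0,\dots,g_i\in S_e$ of successively $R_1$-cyclic edges. Then $\beta\leq\cl(e)$ on $S_e$, and $\beta$ differs by at most one on $R_1$-cyclic edges. If $R$ is large, (L3) and (L5) show that $\cl$ changes by at most $L+1$ along $L+1$ links of a chain. Therefore
\begin{equation}\label{E:floor}
\beta(g)\geq\cl(e)-L-1\quad\text{if $g$ is $R_1$-cyclic with an edge of }S_e.
\end{equation}

\emph{Step 2: Layers.} At each vertex $v$ of $G$ list the edges by decreasing flux, and start a new \emph{group} whenever the flux drops by a factor greater than $4D$. Fluxes in a group agree up to $\kappa$. We build a ranked graph $H$ with labelled edges, starting from the vertices of $G$. For decreasing $j$ we do the following.
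\begin{enumerate}
\item[(a)] Attach, in their order, the groups whose largest flux has $\cl=j$. For $e$ in such a group at $v$, follow $S_e$ from $e^*$ towards $v$ up to the first vertex $y$ that was present before this group. Insert the new vertices directly below $y$ if $e$ enters $v$, and directly above $y$ otherwise. Label the new edges $\cl(e)$. Add $e^*$, with the same label, once both halves are attached.
\item[(b)] For each cycle of diameter at most $Ar'$ that contains an edge $g$ with label $j+1>\beta(g)$, add its missing parts as ears and label them $j$. Far apart cycles are treated simultaneously.
\end{enumerate}
By \eqref{E:floor}, each $S_e$ gives rise to at most $L+1$ layers of ears, and these start only when both halves are attached. So every ear extends to a monotone path with ends on attached parts of $S$ and with at most $n_1$ edges, where $n_1$ depends only on $X$, $A$ and $L$. Fix $\varepsilon$ so that $n$ is much larger than $n_1$. By (L2), different plateaus then meet only near some $Q_e$, and only layers of $S_e$ come near $Q_e$. In particular the vertex $y$ in (a) lies in the plateau of $v$, far from all $Q_{e'}$.

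The path $\gamma_e$ is defined at the time of attachment. From $y$ it continues monotonically until it meets $v$ or a path of an earlier group at $v$. It then runs to $v$ along paths of earlier groups, in either direction. An edge is traversed upwards by all paths of the first group that uses it, and later groups contribute at most a quarter of their flux. Thus $F_0=\sum_eF(e)\gamma_e$ is nonnegative and $\sum_{\gamma_e\ni g}F(e)\leq2F_0(g)$.

\emph{Step 3: Flux.} For an ear edge $g$ with label $j$, form $z_g$ using the parts of the paths $\gamma_e$ that exist at stage $j$. On these $F_0\geq\kappa^{j-1}/2$, and we add $\kappa^{j-2}z_g$. Now every edge of $H$ with label $j$ has flux at least $\kappa^{j-2}/2$, and $j\geq\beta-1$. Complete the ranking. Give each further edge $g$ the label $\beta(g)$ and add $\kappa^{\beta(g)-5}z_g$, with $z_g$ closed in $H$. Both additions are admissible for large $\kappa$. Any edge $g$ with label $j$ satisfies
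\[\kappa^{j-5}\lesssim F'(g)\lesssim\kappa^{j+1}.\]
For the upper bound note that paths and cycles use only edges that exist when they are created.

Let $g$ have the largest label $j$ on a cycle of diameter at most $Ar'$. If $j>\beta(g)$, the whole cycle is present after stage $j-1$, so its labels are at least $j-2$. Otherwise they are at least $\beta(g)-2\geq j-2$. This proves $\mathbf F(Ar',9)$, and (R4) follows from \eqref{E:floor}.

Realize the ranking with $M=5$. Then $\mathbf P(Ar',10)$ and (R2) hold. So does (R1), because no new vertex is a local extremum. It remains to check (R3) for $F_0$. If $t$ is outside the ranges of $u'$ on the plateaus at the ends of $e$, then $e^*$ crosses $t$ exactly if $e$ does. Suppose $t>u(v)$ is inside the range on the plateau of $v$. Summing Kirchhoff's law over its vertices above $t$ shows that the flux through the level $t$, on this plateau and the adjacent edges $e^*$, equals the flux leaving $v$ in $G$. The case $t<u(v)$ is symmetric.
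\end{proof}

\section{Metrics and measures}\label{S:metric}

We iterate the three refinements. Suppose $(u,F_k)$ is a pair on a network $G_k$ at scale $r_k$ that satisfies $\mathbf P(Ar_k,10)$ and $\mathbf F(Ar_k,10)$. Apply Lemma \ref{L:coarse} with $r_k'=r_k/N$. Then apply Lemma \ref{L:potential} with $L=33$, which leads to a scale $r_k''$, and then Lemma \ref{L:flux}, which leads to $r_{k+1}$. By \eqref{E:inherit} the hypothesis of the last lemma holds with an absolute $L$.

The parameters are chosen in the following order. Let $R_{k+1}=Cr_k$, with $C$ large compared with the constants in Lemmas \ref{L:lift} and \ref{L:coarse}. Next choose $A$ and $W$ large, depending only on $X$. This fixes the constants of Lemmas \ref{L:potential} and \ref{L:flux}. Then choose $N$ large. In particular the ranges of the last two refinements, which are $O(r_k/N)$, are small compared with $\delta_1r_k$. Finally choose $\kappa$. From now on $K$ denotes constants that may depend on all parameters, but not on $k$ or on the location, and $\asymp$ refers to such constants.

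We make one more adjustment. A \emph{cut} is a nonempty proper subset $I$ of the edges at a vertex, and $F(I)$ is the net flux out through $I$. A cycle \emph{crosses} $I$ if it contains exactly one edge of $I$. Let $F$ be the output of Lemma \ref{L:flux}. Go through all cycles $z$ of diameter at most $R_{k+1}$. Add to the flow a small multiple of each, chosen so that all cuts crossed by $z$ then have net flux at least $K^{-1}\min_zF$ in absolute value. We can do this with a total relative change of at most $1/N$ on each edge. The result $F_{k+1}$ again satisfies $\mathbf F(Ar_{k+1},10)$, and the adjustment satisfies (R2) and (R3) with range $R_{k+1}$. By \eqref{E:inherit} fluxes along such cycles are comparable. So every cut at a vertex $v$ that is crossed by one of them satisfies
\begin{equation}\label{E:generic}
|F_{k+1}(I)|\geq K^{-1}\min_{e\ni v}F_{k+1}(e).
\end{equation}

To start, let the terminals be a maximal $\varepsilon_0$-separated set of vertices of a network $G_0$, where $\varepsilon_0$ is small and $r_0$ is much smaller than $\varepsilon_0/A$. As there are no small twigs, (N2) shows that every component of $G_0$ minus a vertex contains a terminal. Along a tree send unit flow from all other terminals to one of them, and choose an injective $u$ that increases along the flow. Add monotone ears, and cycles with small generic weights. Then all cuts have nonzero flux, since a cut crossed by no cycle separates terminals. For large $\kappa$ this pair satisfies the hypotheses.

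We now show that the flux is also regular across local cut points.

\begin{lemma}\label{L:harnack}
Adjacent edges of $G_k$ satisfy $F_k(e)\asymp F_k(e')$.
\end{lemma}

\begin{proof}
Divide the edges at a vertex $v$ of $G_k$ into \emph{bunches}, the classes of the equivalence relation generated by being $R_k$-cyclic. Fluxes in one bunch are comparable. Let $\Phi_k(v)$ be the largest flux at $v$ and $\psi_k(v)$ the minimum of $|F_k(I)|$ over all cuts at $v$. Let $\psi^*_k(v)$ be the minimum over the cuts that are unions of bunches. By \eqref{E:generic}, $\psi_k\asymp\Phi_k$ if there is one bunch, and $\psi_k\asymp\psi^*_k$ otherwise. We have to show $\Phi_k\leq K\psi_k$.

Let $S\subset G_{k+1}$ be the subdivision of $G_k$ obtained by composing the three lifts. Suppose $v$ has several bunches in $G_{k+1}$. As in (L4), every edge at $v$ leads to $S\setminus\{v\}$ within distance $Cr_k$ without returning to $v$. Hence $v\in S$, and each bunch contains an edge of $S$. By (R2), $F_{k+1}$ differs from the lift of $F_k$ by cycles of diameter at most $R_{k+1}$. These do not change the net flux of a bunch. There are two cases.

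If $v$ is an inner vertex of some $S_e$, then $\psi_{k+1}^*(v)=F_k(e)\asymp\Phi_{k+1}(v)$. Call such a vertex \emph{fresh}. Also call fresh all vertices with one bunch and all vertices of $G_0$. Fresh vertices satisfy the claim.

Otherwise $v$ is a vertex of $G_k$. By (L3), and since $N$ is large, its bunches in $G_{k+1}$ induce a partition of its edges in $G_k$ that refines the old bunches. Thus $\psi^*_{k+1}(v)\geq\psi_k(v)$, and $\psi^*_{k+1}(v)=\psi^*_k(v)$ if the number of bunches does not increase.

Now let $v$ be a vertex of $G_k$ that is not fresh, and let $i<k$ be the last index at which it was. The number of bunches has increased at most $D$ times since then, so
\[\psi_j(v)\geq K^{-1}\Phi_i(v),\qquad i\leq j\leq k.\]
On the other hand $\Phi_{i+1}(v)\leq K\Phi_i(v)$. By (L1), all other vertices of $G_{i+1}$ within $\delta r_i/4$ of $v$ are fresh. So all fluxes of $G_{i+1}$ within $Cr_{i+1}$ of $v$ are at most $K\Phi_i(v)$. After index $i+1$, both $v$ and the weights of $\nu_t$ move by at most $Cr_{i+1}$ in total. Hence $\Phi_k(v)\leq K\Phi_i(v)$.
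\end{proof}

Let $\omega_k(x)$ be the oscillation of $u$ on the vertices of $G_k$ in $B(x,Ar_k)$. It is comparable to $\rho(e)$ for all nearby edges. We have
\begin{equation}\label{E:decay}
K^{-1}\omega_k(x)\leq\omega_{k+1}(x)\leq(1-\kappa^{-10})\,\omega_k(x).
\end{equation}
The first inequality holds because old vertices keep their values. For the second, (R1) bounds $\omega_{k+1}(x)$ by the oscillation on $G_k$ in $B(x,Ar_k/2)$. At most one of the two extremal vertices there is a terminal, and the other has a neighbor with a more extreme value. By (R1) and \eqref{E:decay} the potentials converge to a continuous function $u$ on $X$.

Let $\mu_k=\int\nu_t\,dt$ be the distribution of the masses on $G_k$. By (R3) these measures converge weakly to a measure $\mu$ with $\mu_k(U)\leq\mu(U^{Cr_k})$ and $\mu(U)\leq\mu_k(U^{Cr_k})$. By Lemma \ref{L:harnack}, (R4) and \eqref{E:decay}, nearby edges of $G_k$ and $G_{k+1}$ have comparable masses. Therefore $\mu$ is doubling, and
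\begin{equation}\label{E:volume}
\mu(B(x,r_k))\asymp F_k(e)\rho(e)\quad\text{for edges $e$ of $G_k$ within $Cr_k$ of }x.
\end{equation}

Put $q(x,y)=\omega_k(x)$ if $r_{k+1}<|x-y|\leq r_k$, and $q(x,y)=\omega_0(x)$ if $|x-y|>r_0$. Then $q(x,y)\asymp q(y,x)$ and $|u(x)-u(y)|\leq Kq(x,y)$. The \emph{cost} of a finite chain of points is the sum of $q(x_i,x_{i+1})+q(x_{i+1},x_i)$ over its steps. Let $d(x,y)$ be the infimal cost of a chain from $x$ to $y$.

\begin{lemma}\label{L:metric}
We have $d\asymp q$, and $d$ is a quasisymmetric metric.
\end{lemma}

\begin{proof}
Let $m_k(x)$ be the second smallest of the numbers $|u(a)-u(x)|$, where $a$ runs through the vertices of $G_k$ in $B(x,Ar_k)$. Then $\kappa^{-10}\omega_k/2\leq m_k\leq\omega_k$. Call a chain starting at $x$ \emph{$k$-cheap} if it leaves $B(x,Ar_k/2)$ and costs less than $\theta m_k(x)$. We show that there are no such chains if $\theta$ is small. This gives $d\asymp q$, and quasisymmetry follows from \eqref{E:decay}.

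Take a $k$-cheap chain, stopped at its first exit, and write $m=m_k(x)$ and $t=u(x)$. For small $\theta$ all its steps have length at most $r_{k+1}$, and $|u-t|\leq K\theta m$ along it. Some subchain of diameter at least $r_k$ stays at distance $Ar_k/10$ from the vertex in $B(x,Ar_k)$ whose value is closest to $t$. By \eqref{E:plateau}, within $r_k$ of this subchain all values of the first refinement differ from $t$ by at least $m/2$.

This subchain contains at least $N/10$ subchains without common steps, each of which leaves the ball of radius $Wr_k''/2$ about its first point. Consider one of them and the concentric ball of radius $Wr_k''$. By \eqref{E:sep}, the values of the second refinement in this ball that lie within $m/4$ of $t$ are $cm/4$-separated. Let $a$ be the vertex whose value is closest to $t$. All other values in the ball differ from $t$ by at least $c_1m$, where $c_1$ does not depend on $N$ or $\kappa$. They also differ from $t$ by at least half the smallest difference in the ball.

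Choose a further subchain that stays at distance $Wr_k''/10$ from $a$, starts at some $y$, and leaves $B(y,Ar_{k+1}/2)$. By $\mathbf P(Wr_k'',4)$ and \eqref{E:plateau} with $M=5$, all values on $G_{k+1}$ in $B(y,Ar_{k+1})$ differ from $t$ by at least $c_1m/2$. So $m_{k+1}(y)\geq c_1m/4$ if $\theta$ is small.

One of these subchains costs less than $10\theta m/N$. It is $(k+1)$-cheap if $N\geq40/c_1$. Repeating the argument, we find arbitrarily short nontrivial steps in a finite chain, which is impossible.
\end{proof}

\section{Poincar\'e inequalities}\label{S:PI}

Fix $J$ and a function $f$ on the vertices of $G_J$. Through the subdivisions it restricts to all earlier networks. Let $df(e)$ be its increment along $e$, and put
\[E_k(U)=\Big(\sum_{e\subset G_k\cap U}F_k(e)\rho(e)\Big|\frac{df(e)}{\rho(e)}\Big|^p\Big)^{1/p}.\]
By (R2) and H\"older's inequality, the corresponding energy of any pair on $U$ is at most $C$ times that of a refinement of range $R$ on $U^{CR}$. So the energies of the intermediate pairs between $G_{j-1}$ and $G_j$ are controlled by $E_j$.

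\begin{lemma}\label{L:monotone}
If $N$ and then $\kappa$ are large, $E_k(U)\leq CE_J(U^{Cr_k})$ for all $k\leq J$ and $U\subset X$.
\end{lemma}

\begin{proof}
Let $k<J$, let $e$ be an edge of $G_k$, and put $m_e=F_k(e)\rho(e)$ and $B_e=e^{Cr_k}$. Let $S_e$ and $e^*$ refer to the first refinement. Choose a $C/r_k$-Lipschitz function $0\leq\chi\leq1$ that equals one on $e^*$ and vanishes beyond distance $\delta_1r_k/2$ from it. For the first refinement and all later pairs consider
\[T=\sum_gF(g)\chi(g)\,df(g),\]
where $\chi(g)$ is the value at the lower end of $g$. By Lemma \ref{L:coarse} and (R3), each of these pairs has mass at most $Cm_e$ within $3\delta_1r_k/4$ of $e^*$. Here the adjustment leading to $F_{k+1}$ is estimated edge by edge. By H\"older's inequality, the sum of $F|df|$ over this region is at most $Cm_e^{1-1/p}$ times the energy there.

For the first refinement, all edges other than $e^*$ in $S_e$ or in this region have total mass at most $C(N)\kappa^{-1}m_e$. Hence
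\[F_k(e)|df(e)|\leq2|T|+C(N)(\kappa^{-1}m_e)^{1-1/p}E_{k+1}(B_e).\]
Next consider a later step of range $R$. The signed sum of $df$ along a cycle vanishes, and along $\gamma_{e'}$ it equals $df(e')$. So by (R2), the change in $T$ involves only differences of $\chi$ over distances $CR$. It is at most $CR/r_k$ times the sum of $F|df|$ over the above region. For the adjustment leading to $F_{k+1}$ the same holds with the factor $1/N$ instead. These factors add up to $O(1/N)$. At the last index we have $|T|\leq Cm_e^{1-1/p}E_J(B_e)$. Altogether
\[m_e^{1/p}\frac{|df(e)|}{\rho(e)}\leq CE_J(B_e)+\sum_{j=k+1}^J\varepsilon_{j-k}E_j(B_e),\]
where $\sum_i\varepsilon_i$ is as small as we wish. The overlap of the sets $B_e$ is at most $C$. Taking $\ell_p$-norms over $e\subset U$ gives
\[E_k(U)\leq CE_J(U^{Cr_k})+\tfrac12\max_{k<j\leq J}E_j(U^{Cr_k}).\]
By downward induction on $k$ we obtain $E_k(U)\leq2CE_J(U^{2Cr_k})$.
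\end{proof}

We prove Theorem \ref{T:main}.

\begin{proof}
Let $f$ be $d$-Lipschitz and $B=B(x,r_k)$. Restrict $f$ to $G_J$, and from there to the earlier networks. For $y\in X$ let $f_j(y)$ be the value at a vertex of $G_j$ nearest to $y$. The vertices that define $f_j(y)$ and $f_{j+1}(y)$ are joined by at most $K$ edges of $G_{j+1}$ in $B(y,Cr_j)$. By \eqref{E:volume},
\[|f_{j+1}(y)-f_j(y)|^p\leq K\,\omega_j(y)^p\,\frac{E_{j+1}(B(y,Cr_j))^p}{\mu(B(y,r_j))}.\]
The oscillation of $f_k$ on $B$ is bounded in the same way by $E_k$. We integrate over $B$ and sum over $j\geq k$, using \eqref{E:decay} and Lemma \ref{L:monotone}. This gives
\[\|f_J-f_k(x)\|_{L_p(B,\mu)}\leq K\omega_k(x)E_J(B(x,Cr_k)).\]
As $J\to\infty$, $f_J\to f$ uniformly. By \eqref{E:volume} we also have
\[E_J(B(x,Cr_k))^p\leq K\int_{B(x,2Cr_k)}\Big(\frac{\operatorname{osc}_{B(y,Cr_J)}f}{\omega_J(y)}\Big)^p\mu(dy).\]
By Lemma \ref{L:metric} the integrand is uniformly bounded, and its upper limit is at most $K(\Lip f)^p$. Therefore
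\[\int_B|f-f_B|^p\,d\mu\leq K\omega_k(x)^p\int_{B(x,2Cr_k)}(\Lip f)^p\,d\mu.\]
The same argument with $k=0$ applies to $B=X$. By Lemma \ref{L:metric}, \eqref{E:decay} and doubling, $(X,d,\mu)$ is a $p$-PI space. Finally replace $d$ by its length metric. For $p=2$ Cheeger's form has the stated properties.
\end{proof}

\section{Appendix}\label{S:App}

We prove Theorem \ref{T:networks}. Let $\phi:B(x,r)\to X$ be a chart given by self-similarity. Since $X$ is uniformly locally arcwise connected, there is $s>0$ such that all points of $B(\phi(x),s)$ are joined to $\phi(x)$ by arcs of diameter less than $1/(2L_0)$. Such arcs cannot leave $\phi(B(x,r/2))$, so this set contains $B(\phi(x),s)$. Pulling arcs back shows that any $x,y$ are joined by an arc of diameter at most $C|x-y|$. Pulling finite covers back shows that $X$ is doubling.

Call a graph \emph{$\delta$-fat} at scale $r$ if (N3) holds with $\sigma/2-\delta r$ in place of $\sigma/2$, and with the separation required for all disjoint \emph{cells}, that is, pieces, their endpoints and vertices. Every graph is $\delta$-fat for some $\delta$. Self-similarity makes this uniform for local constructions.

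\begin{lemma}\label{L:models}
Fix $\Lambda,\delta,\eta>0$. Consider a family of triples $(G,x,r)$, where $r$ is small and $G$ is $\delta$-fat at scale $r$ with edges of diameter at most $\Lambda r$. Cells may carry marks from a finite set. For each triple let a modification of $G$ inside $B(x,\Lambda r)$ be given. Then there are $\delta'>0$ and finitely many model triples with the following property.

Each $G$ can be deformed inside $B(x,10\Lambda r)$ so that on $B(x,3\Lambda r)$ it is the image of a model under an open embedding. After rescaling, this embedding changes distances by at most $\eta r$. The deformation keeps the combinatorics, moves cells by at most $\eta r$, changes the numbers $\min(\sigma,\Lambda r)$ by at most $\eta r$, and preserves sides. Transferring the modification of the model then gives a $\delta'$-fat graph.
\end{lemma}

\begin{proof}
Use a chart $\phi$ at $x$ whose radius is a fixed multiple of $r$, so large that $\phi(B(x,20\Lambda r))\subset B(\phi(x),s/2)$. Record the combinatorics, marks and sides of the cells that meet $B(x,8\Lambda r)$. Up to an error $\eta'$ also record $\phi(x)$, the images of these cells in the Hausdorff metric, the numbers $\min(\sigma/r,\Lambda)$, and the function $|\phi^{-1}y-\phi^{-1}z|/r$ on $B(\phi(x),s)$. By compactness and the Arzel\`a--Ascoli theorem finitely many records occur. Choose one model for each.

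If $\phi_*$ is the chart of the model, then $\phi^{-1}\circ\phi_*$ is the required embedding, and it is $L_0^2$-bi-Lipschitz after rescaling. Replace the cells meeting $B(x,4\Lambda r)$ by the images of their counterparts, always replacing all pieces at a vertex together. Seams then occur only at subdivision points inside edges. There we prolong the old piece by a short arc until it first meets the new one, and discard the excess. If $\eta'$ is small compared with $\delta$ and $\eta$, the graph remains $\delta/2$-fat. The finitely many modified models can be subdivided so finely that their images are uniformly fat.
\end{proof}

We apply local operations around the points of a maximal $r$-separated set, in rounds of far apart centers and always through Lemma \ref{L:models}. The number of rounds depends only on $X$. So the final fatness is uniform, and the accumulated errors are less than $r/10$ if $\eta$ is small. It thus suffices to describe the operations qualitatively, with controlled diameters.

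To \emph{add an arc} $\alpha$ with ends on $G$, divide $G$ into tiny arcs. Move along these to the last point of $\alpha$ on them, and follow $\alpha$ whenever no such move is possible. This adds finitely many subarcs of $\alpha$ as ears, and it joins the ends of $\alpha$ within any given neighborhood of $\alpha$.

\emph{Step 1: A skeleton.} Start with the separated set and add short arcs between its points at distance at most $4r$. The result $G_0$ satisfies (N1) and the first part of (N2), with a constant $C_1$ that is stable under the later deformations. We may assume each point of $X$ is joined to $G_0$ by an arc of diameter at most $C_1r$. The germs of $G_0$ at any of its points are called \emph{branches}, and $\sigma$ is defined for them as before. There is $C_2\geq10C_1$ with the following property.
\begin{enumerate}
\item[($*$)] If an arc $\alpha$ joins two points of $G_0$ and avoids $y$, then they are joined in $(G_0\cap\alpha^{2C_2r})\setminus\{y\}$, up to jumps between branches at $y$ with $\sigma<C_2r$. Jumps occur only if $y\in\alpha^{C_2r}$.
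\end{enumerate}
Indeed, connect to $G_0$ finitely many points where $\alpha$ enters or leaves $B(y,10C_1r)$, and follow the parts outside $B(y,5C_1r)$ in $G_0$. Each remaining part joins two points of $G_0$ close to $y$, and these are joined in $G_0$ to branches at $y$ within distance $C_2r$.

\emph{Step 2: Bypasses.} Call two branches \emph{linked} if $\sigma<2C_2r$. We add arcs so that at every vertex on $G_0$, including the newly created ones, linked branches lie on a common cycle of diameter at most $Cr$.

Call an edge of $G_0$ a \emph{bridge} if it lies on no cycle of $G_0$ of diameter at most $200C_2r$. Inner points of other edges need no treatment. By ($*$), an inner point of a bridge whose branches are not linked has $\sigma\geq50C_2r$. To treat a bridge, divide it at the current vertices. In each part that has unlinked inner points, let $[y,y']$ be the smallest arc containing them. Make $y,y'$ vertices and call $(y,y')$ \emph{sealed}. By approximation, a sealed branch at $y$ or $y'$ has $\sigma\geq40C_2r$ with every other branch.

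All arcs added below have diameter at most $8C_2r$ and end on $G_0$ outside the sealed intervals. Such an arc can pass from one of its ends to $(y,y')$ only through $y$ or $y'$. Otherwise, following it back in $G_0$ would produce a loop that contradicts the last bound. So if the arc meets $(y,y')$, we replace its part between $y$ and $y'$ by $[y,y']$. In this way sealed intervals never receive new vertices.

For each linked pair at a vertex $y$ of $G_0$ or of the divided bridge, add an arc that joins the two branches in $B(y,2C_2r)\setminus\{y\}$. There remain finitely many open intervals $I$ of linked points on the bridge, and we put all their points on small cycles. The cycle made for one point serves a neighborhood of it. By compactness it suffices to serve the points of $I$ close to an end $y$ of $I$.

Fix $y_0\in I$. As the points of $I$ are linked, no third point separates $y_0$ from $y$ in $B(y,4C_2r)$. In a locally compact, locally connected metric space, two such points are joined by two arcs that have only their ends in common, \cite{Wh}. If one of these meets another edge at $y$ arbitrarily close to $y$, we let it end along that edge and add it. Otherwise take tiny final parts of both arcs. From the first point of $\bar I$ on them, reroute $I$ along the part that contains this point. This is an arbitrarily small change of $G_0$. The other arc now approaches $y$ outside the graph, and we add it. In both cases we obtain a cycle through a final segment of $I$, including the rerouted part.

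The resulting graph $G$ satisfies (N2). Indeed, ears have distinct ends. So for any vertex $v$, each point of $G\setminus\{v\}$ is joined to $G_0\setminus\{v\}$ in $G\setminus\{v\}$ within distance $Cr$. Now apply ($*$) and realize the jumps along the cycles just constructed.

\emph{Step 3: Sides.} Let $C_2$ now be the constant in ($*$) for $G$ itself. By (N2), edges with $\sigma<2C_2r$ lie on a common cycle of diameter at most $Cr$. Suppose a vertex $v$ of degree at least four has a side with three or more edges. Arbitrarily close to $v$ there is an arc that joins two edges $e_1,e_2$ of this side and is otherwise disjoint from $G$. Reroute the end of $e_1$ along it, so that $e_1$ ends at a new vertex on $e_2$. This lowers the degree of $v$, and all cycles persist with tiny changes. If $e_3$ is a third edge of the side, the cycles through the pairs among $e_1,e_2,e_3$ yield cycles through all pairs of edges at the new vertex. After finitely many such moves (N4) holds, and (N2) follows again from ($*$). This proves Theorem \ref{T:networks}.

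\end{document}
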